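# The Premet–Skryabin conjecture, and the first Kac–Weisfeiler conjecture in characteristics two and three

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the Premet–Skryabin conjecture in every characteristic: a restricted Lie algebra has a semisimple reduced enveloping algebra if and only if some coadjoint stabiliser is a torus. We prove the first Kac–Weisfeiler conjecture for all restricted Lie algebras in characteristics 2 and 3. In any characteristic $p$, we prove it for restricted Lie algebras of index at most 3 and for restricted subalgebras of $\mathfrak{gl}_N$ with $N\le 2p$.

## 1. Introduction

Let $k$ be an algebraically closed field of characteristic $p>0$. Let $\mathfrak g$ be a restricted Lie algebra of finite dimension $n$ over $k$, and let $U=U(\mathfrak g)$. For $\chi\in\mathfrak g^*$ put

$$U_\chi=U/\big(x^p-x^{[p]}-\chi(x)^p : x\in\mathfrak g\big),\qquad \mathfrak g_\chi=\{x\in\mathfrak g:\chi([x,\mathfrak g])=0\}.$$

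Let $\operatorname{ind}\mathfrak g=\min_\chi\dim\mathfrak g_\chi$, and let $M(\mathfrak g)$ be the maximal dimension of a simple $\mathfrak g$-module. A *torus* is an abelian restricted Lie algebra, possibly zero, with injective $p$-map. We consider two conjectures.

**KW1** (Kac–Weisfeiler, 1971 [WK]). $M(\mathfrak g)=p^{(n-\operatorname{ind}\mathfrak g)/2}$.

**PS** (Premet–Skryabin, 1999 [PS]). Some $U_\eta$ is semisimple if and only if some $\mathfrak g_\chi$ is a torus.

### Previous results

Premet and Skryabin proved that $M(\mathfrak g)\ge p^{(n-\operatorname{ind}\mathfrak g)/2}$ always holds. They also proved that if some $\mathfrak g_\chi$ is a torus, then KW1 holds and $U_\eta$ is semisimple for generic $\eta$ [PS, Theorem 4.4 and §5.4].

The other implication of PS was known in the following cases:

- solvable $\mathfrak g$ with $p>2$ (Skryabin; see the discussion of Problem 5 in [BF]);
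- $\dim\mathfrak g<p$ with a normalized $p$-map (Shi [Sh]);
- the restricted Melikian algebra (Ma [Ma]).

KW1 is known for completely solvable algebras [WK] and for particular families, such as truncated current algebras of standard reductive groups [CT]. Martin, Stewart and Topley proved it for restricted subalgebras of $\mathfrak{gl}_N$ when $p$ exceeds a non-explicit bound [MST]. Shi recently proved it for $p>\dim\mathfrak g$, and hence for restricted subalgebras of $\mathfrak{gl}_N$ when $p>N^2$ [Sh, Theorem D]. Ma proved it for the restricted Melikian algebra, which has index 3 and no toral stabiliser [Ma].

### New results

**Theorem A.** *In every characteristic $p>0$, the following are equivalent.*

1. *Some $U_\eta$ is semisimple.*
2. *Some $U_\eta$ has a simple projective module.*
3. *Some $\mathfrak g_\chi$ is a torus.*

*Moreover, some $U_\eta$ is a simple algebra if and only if $\operatorname{ind}\mathfrak g=0$.*

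This settles PS. The last assertion settles the conjecture on Frobenius Lie algebras recorded in [MST, §3].

**Theorem B.** *KW1 holds for every restricted Lie algebra in characteristic 2 or 3.*

**Theorem C.** *In every characteristic $p>0$, KW1 holds in each of the following cases.*

1. *$\operatorname{ind}\mathfrak g\le 3+\dim C(\mathfrak g)$, where $C(\mathfrak g)$ is the centre of $\mathfrak g$.*
2. *$\mathfrak g$ has a restricted representation of dimension at most $2p$ with central kernel. This includes all $\mathfrak g$ with $\dim\mathfrak g\le2p$ and all restricted subalgebras of $\mathfrak{gl}_N$ with $N\le2p$.*

Theorem C improves the bound $p>N^2$ to $p\ge N/2$, and it extends the Melikian case to all algebras of index at most 3. We do not prove KW1 for arbitrary $\mathfrak g$ when $p\ge5$.

### Method

Our lifting argument in §4 resembles the mechanism by which Choi, Molev and Suh construct generators of $W$-algebras for non-reductive Lie algebras [CMS, §3.3], following De Sole and Kac. One filters the complex that computes quantum invariants so that its leading differential is $\varphi:x\mapsto x\cdot\chi$. The kernel of $\varphi$ gives candidate generators, and the cokernel contains the obstructions to lifting them. Neither an $\mathfrak{sl}_2$-triple nor a nondegenerate invariant form is needed. In [CMS] the relevant map $\varphi$ is surjective, so every candidate lifts.

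We work with the adjoint action of all of $\mathfrak g$ at a generic $\chi$. The cokernel is now $\mathfrak g_\chi^*$, which is usually nonzero. We show that the obstruction vanishes by evaluating it on one element $a\in\mathfrak g_\chi$ at a time. This requires understanding $U$ only as a module over the single operator $\operatorname{ad}a$.

### Notation and standard facts

Let $U_m$ be the PBW filtration, with $U_m=0$ for $m<0$. Let $S=\bigoplus S_m=S(\mathfrak g)=k[\mathfrak g^*]$, and let $\sigma_m:U_m\to S_m$ be the symbol map. Put $\xi(x)=x^p-x^{[p]}\in U$. For any basis $x_1,\dots,x_n$ of $\mathfrak g$, the $\xi(x_i)$ freely generate the $p$-centre $Z_p$. It lies in the centre $Z$ of $U$, and $U$ is free of rank $p^n$ over it.

**(F1)** (Zassenhaus [Z].) $M(\mathfrak g)^2\cdot\operatorname{rank}_{Z_p}Z=p^n$.

**(F2)** Suppose that $\mathfrak g$ acts on a field $L\supset k$ through a restricted homomorphism $\mathfrak g\to\operatorname{Der}_kL$. The $L$-span $\mathcal D$ of the image is closed under brackets and $p$-th powers. Jacobson's Galois theory [J2, Ch. IV, §8] therefore gives
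$$[L:L^{\mathfrak g}]=p^{\dim_L\mathcal D},\qquad \mathcal D=\operatorname{Der}_{L^{\mathfrak g}}L.$$

**(F3)** Call $\chi$ *regular* if $\dim\mathfrak g_\chi=\operatorname{ind}\mathfrak g$. Regular forms make up a dense open set. Their stabilisers are abelian, by the Duflo–Vergne argument. Indeed, for $\psi\in\mathfrak g^*$ the form $(\chi+t\psi)([\,,])$ has rank at most that of $\chi([\,,])$. So its Schur complement on $\mathfrak g_\chi$, which is $t\psi([\,,])+O(t^2)$, vanishes.

For regular $\chi$, the Fitting decomposition of the $p$-map then gives $\mathfrak g_\chi=\mathfrak t_\chi\oplus\mathfrak n_\chi$. The $p$-map is bijective on $\mathfrak t_\chi$ and nilpotent on $\mathfrak n_\chi$.

## 2. Pure derivations

A derivation $\delta$ of $\mathfrak g$ extends to derivations of $U$ and $S$. Call $\delta$ *restricted* if $\delta Z_p=0$. Inner derivations are restricted, and so are $p$-th powers of restricted derivations. Call $\delta$ *pure* if
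$$\mathfrak g\cap\delta U=\delta\mathfrak g .$$

The first lemma uses Mil'ner's set-partition construction (see [FP]).

**Lemma 2.1.** *Let $\delta$ be pure and let $\chi\in\mathfrak g^*$ vanish on $\delta\mathfrak g$. Then $\sigma_m(v)(\chi)=0$ for every $v\in U_m\cap\delta U$.*

*Proof.* If $m=0$ then $v=0$, since $\delta U\subset\mathfrak gU$. Let $m\ge1$. By purity, $\chi$ extends to a linear form $f$ on $U$ that vanishes on $\delta U$. Define a linear form on the tensor algebra of $\mathfrak g$ by
$$\tau(y_1\otimes\cdots\otimes y_l)=\sum_{\{I_1,\dots,I_m\}}f(y_{I_1})\cdots f(y_{I_m}).$$
The sum runs over unordered partitions of $\{1,\dots,l\}$ into $m$ nonempty blocks. Here $y_I\in U$ is the product of the $y_i$, $i\in I$, in increasing order of $i$.

Compare a word with the word obtained by exchanging $y_i$ and $y_{i+1}$. Partitions that separate $i$ from $i+1$ contribute the same total to both. The other partitions contribute to the difference exactly the value of $\tau$ on the word with $[y_i,y_{i+1}]$ in place of these two letters. Hence $\tau$ descends to $U$.

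By the Leibniz rule, $\tau(\delta(y_1\cdots y_l))$ is a sum of products each containing a factor $f(\delta y_I)=0$. So $\tau(\delta U)=0$. Finally, $\tau$ vanishes on $U_{m-1}$ and $\tau(y_1\cdots y_m)=\prod_i\chi(y_i)$. Thus $\tau(v)=\sigma_m(v)(\chi)$ for $v\in U_m$. ∎

Let $R=k[c]/(c^p)$, with $c$ acting on tensor products by the Leibniz rule. For $1\le l\le p$ let $J_l$ be the Jordan block with basis $y,cy,\dots,c^{l-1}y$. Let $B_d(J_l)\subset S_d(J_l)$ be the span of the monomials in which $y$ has exponent less than $p$. It is a submodule, and as $R$-modules
$$S(J_l)=k[y^p]\otimes\bigoplus_{d\ge0}B_d(J_l). \tag{1}$$

The next lemma is an infinitesimal analogue of a result of Almkvist and Fossum [AF].

**Lemma 2.2.** *The $R$-module $B_d(J_l)$ is free whenever $d>p-l$.*

*Proof.* For $l\ge2$ and $d\ge1$, multiplication by $c^{l-1}y$ gives an exact sequence
$$0\to B_{d-1}(J_l)\to B_d(J_l)\to B_d(J_{l-1})\to0 .$$
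Since $R$ is local and self-injective, if two terms are free then so is the third.

For $0<d<p$, the module $B_d(J_p)=S_d(J_p)$ is a direct summand of the free module $J_p^{\otimes d}$. Descending induction on $l$ shows that $B_d(J_l)$ is free for $p-l<d<p$. In particular, $B_{p-1}(J_l)$ is free for $l\ge2$. Also $B_d(J_1)=0$ for $d\ge p$. Induction on $d+l$ now proves the claim for all $d\ge p$. ∎

**Proposition 2.3.** *Let $c$ be a restricted derivation of $\mathfrak g$ with $c^p=0$. There is an isomorphism of $R$-modules $s:S\to U$ that is the identity on $k\oplus\mathfrak g$ and satisfies $s(S_m)\subset U_m$ and $\sigma_ms=\mathrm{id}$ on $S_m$. In particular, $c$ is pure.*

*Proof.* The derivation $c^p$ vanishes on $\mathfrak g$, hence on $U$ and $S$. Decompose $\mathfrak g=J^1\oplus\cdots\oplus J^t$ into Jordan blocks.

Let $J$ be one of these blocks, with generator $y$. The inclusion $B_d(J)\subset S_d$ lifts to an $R$-linear map $s:B_d(J)\to U_d$. For $d<p$ use symmetrisation. For $d\ge p$ use the freeness given by Lemma 2.2.

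Using (1), extend $s$ to $S(J)$ by $s(y^{pj}b)=\xi(y)^js(b)$. This is $R$-linear because $c\,\xi(y)=0$. Finally put
$$s(f_1\cdots f_t)=s(f_1)\cdots s(f_t),\qquad f_i\in S(J^i).$$
This map is $R$-linear and induces the identity on associated graded spaces, so it is bijective. Thus $\mathfrak g$ is a direct summand of the $R$-module $U$, which implies purity. ∎

## 3. Proof of Theorem A

The implication (1)⇒(2) is trivial, and (3)⇒(1) is the theorem of Premet and Skryabin quoted above. We prove (2)⇒(3).

Let $u(\mathfrak g)$ be the restricted enveloping algebra. Its space of left integrals $\{w:\mathfrak gw=0\}$ is one-dimensional [LS]. Let $\Lambda$ span it. The equality $X^{\mathfrak g}=\Lambda X$ holds for $X=u(\mathfrak g)$, hence for every projective $u(\mathfrak g)$-module $X$.

Let $P$ be a simple projective $U_\eta$-module. Then $\operatorname{End}_kP=P\otimes P^*$ is a projective $u(\mathfrak g)$-module, because
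$$\operatorname{Hom}_{u(\mathfrak g)}(P\otimes P^*,X)\cong\operatorname{Hom}_{U_\eta}(P,P\otimes X)$$
is exact in the restricted module $X$. Hence $\mathrm{id}_P\in\Lambda\cdot\operatorname{End}_kP$.

The adjoint action makes $U$ a $u(\mathfrak g)$-module. The map $U\to\operatorname{End}_kP$ is equivariant, and it is surjective because $P$ is simple. So there is $v\in U$ with
$$z:=\Lambda\cdot v\ne0 .$$
Let $f\in S$ be the leading symbol of $z$. Choose a regular $\chi$ with $f(\chi)\ne0$.

Suppose that $0\ne a\in\mathfrak g_\chi$ satisfies $a^{[p]}=0$. The algebra $u(\mathfrak g)$ is a free left module over $k[a]/(a^p)$, and $a\Lambda=0$. Hence $\Lambda\in a\,u(\mathfrak g)$, and therefore $z\in[a,U]$. By Proposition 2.3, $\operatorname{ad}a$ is pure. Lemma 2.1 now gives $f(\chi)=0$, a contradiction.

So the $p$-map of the abelian algebra $\mathfrak g_\chi$ is injective, and $\mathfrak g_\chi$ is a torus.

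For the last assertion, note that $\dim U_\eta=p^n$. So some $U_\eta$ is simple if and only if $M(\mathfrak g)^2=p^n$. If some $U_\eta$ is simple, or if $\operatorname{ind}\mathfrak g=0$, then (3) holds, and so KW1 holds by [PS]. Under KW1, the conditions $M(\mathfrak g)^2=p^n$ and $\operatorname{ind}\mathfrak g=0$ are equivalent. ∎

## 4. Lifting invariants

Let $\mathfrak g_\chi^\circ\subset\mathfrak g_\chi$ be the span of

- the elements $a^{[p]}$ with $a\in\mathfrak g_\chi$, and
- the elements $a\in\mathfrak g_\chi$ for which $\operatorname{ad}a$ is pure.

**Theorem 4.1.** *If $\dim\mathfrak g_\chi/\mathfrak g_\chi^\circ\le1$ for all $\chi$ in a Zariski dense subset of $\mathfrak g^*$, then KW1 holds for $\mathfrak g$.*

The proof occupies this section. Put $r=\operatorname{ind}\mathfrak g$ and $K=\operatorname{Frac}S$, and fix a basis $x_1,\dots,x_n$ of $\mathfrak g$.

### The leading differential

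Let $\varphi:K\otimes\mathfrak g\to\operatorname{Der}_kK$ be the $K$-linear extension of the adjoint action, and let $\mathfrak z=\ker\varphi$. The matrix of $\varphi$ is $([x_i,x_j])$, so $\dim_K\mathfrak z=r$. By (F2),
$$[K:K^{\mathfrak g}]=p^{n-r},\qquad [K^{\mathfrak g}:K^p]=p^r. \tag{2}$$

For $f\in K$ put $df=\sum_i(\partial f/\partial x_i)\otimes x_i$. If $f\in K^{\mathfrak g}$, then $df\in\mathfrak z$. By (F2), the derivations that kill $K^{\mathfrak g}$ form a $K$-space of dimension $n-r$. Hence the $df$ with $f\in K^{\mathfrak g}$ span $\mathfrak z$.

A *restricted cocycle* is a $k$-linear map $\gamma:\mathfrak g\to K$ such that
$$\gamma([x,y])=x\cdot\gamma(y)-y\cdot\gamma(x),\qquad \gamma(x^{[p]})=x^{p-1}\cdot\gamma(x).$$
We extend it $K$-linearly to $K\otimes\mathfrak g$.

**Lemma 4.2.** *If a restricted cocycle $\gamma$ vanishes on $\mathfrak z$, then there is $v\in K$ with $\gamma(x)=x\cdot v$ for all $x\in\mathfrak g$.*

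*Proof.* Extend the action of $\mathfrak g$ to the rational function field $K(T)$ by $x\cdot T=\gamma(x)$. The cocycle identities say that this is a restricted action. It commutes with $\partial_T$.

If an element of $K(T)\otimes\mathfrak g$ kills $K$, then it lies in $K(T)\otimes_K\mathfrak z$, so it also kills $T$. Hence $\partial_T$ is not in the $K(T)$-span of the image of $\mathfrak g$. By (F2) there is an invariant $w\in K(T)$ with $\partial_Tw\ne0$.

After multiplying by a $p$-th power we may assume $w\in K[T]$. Write $w=\sum_jw_jT^{pj}$ with $\deg_Tw_j<p$. Each $w_j$ is invariant, and one of them has degree $m$ with $1\le m<p$. Applying $\partial_T^{m-1}$ to it gives an invariant $\alpha T+\beta$ with $\alpha,\beta\in K$ and $\alpha\ne0$. Then $\alpha\in K^{\mathfrak g}$, and $v=-\beta/\alpha$ has the required property. ∎

### The deformation

Let $U_\hbar=\bigoplus_mU_m\hbar^m\subset U[\hbar]$ be the Rees algebra, so that $U_\hbar/\hbar U_\hbar=S$. It is free of rank $p^n$ over the central polynomial ring
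$$Q=k[\hbar,\hbar^p\xi(x_1),\dots,\hbar^p\xi(x_n)].$$
The localisation $\mathcal O=Q_{(\hbar)}$ is a discrete valuation ring with residue field $K^p$. Put $A=\mathcal O\otimes_QU_\hbar$. Then $A/\hbar A=K$ and $\hbar^jA\cap U_\hbar=\hbar^jU_\hbar$.

The adjoint action of $\mathfrak g$ on $U[\hbar]$ preserves $U_\hbar$. It induces a restricted $\mathcal O$-linear action on $A$, which reduces to the adjoint action on $K$. By flat base change, $\operatorname{rank}_{\mathcal O}A^{\mathfrak g}=\operatorname{rank}_{Z_p}Z$.

For $j\ge1$ let $L_j\subset K$ be the image of
$$\{u\in A:[\mathfrak g,u]\subset\hbar^jA\}.$$
These are $K^p$-subspaces, and $K^{\mathfrak g}=L_1\supset L_2\supset\cdots$. The Smith normal form of the differential $A\to\operatorname{Hom}_k(\mathfrak g,A)$ shows that
$$\dim_{K^p}L_j=\operatorname{rank}_{\mathcal O}A^{\mathfrak g}\qquad\text{for } j\gg0.$$
By (F1) and (2), **KW1 holds if $L_j=K^{\mathfrak g}$ for all $j$.**

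### The obstruction

Fix $j\ge1$. For $u\in U_\hbar$ with $[\mathfrak g,u]\subset\hbar^jU_\hbar$, define
$$\gamma_u(x)=\hbar^{-j}[x,u]\bmod\hbar\ \in S .$$
This is a restricted cocycle. It has three further properties.

**(a)** *If $\gamma_u(\mathfrak z)=0$, then the reduction of $u$ lies in $L_{j+1}$.*

Take $v$ as in Lemma 4.2, and let $\tilde v\in A$ lift it. Then $u-\hbar^j\tilde v$ is invariant modulo $\hbar^{j+1}$ and has the same reduction as $u$.

**(b)** *For every $\chi$, the linear form $x\mapsto\gamma_u(x)(\chi)$ vanishes on $\mathfrak g_\chi^\circ$.*

Let $a\in\mathfrak g_\chi$. Then $\gamma_u(a^{[p]})=a^{p-1}\cdot\gamma_u(a)$ lies in the ideal $[a,\mathfrak g]S$, so it vanishes at $\chi$.

Next write $u=\sum_mu_m\hbar^m$ with $u_m\in U_m$. Then $[a,u_m]\in U_{m-j}$ and
$$\gamma_u(a)=\sum_m\sigma_{m-j}([a,u_m]).$$
If $\operatorname{ad}a$ is pure, each term vanishes at $\chi$ by Lemma 2.1.

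**(c)** *If $w\in U_\hbar$ has reduction $f$, then $[w,u]\in\hbar^{j+1}U_\hbar$ and*
$$\hbar^{-j-1}[w,u]\equiv\gamma_u(df)\pmod\hbar .$$

This holds for the generators $w=\hbar$ and $w=\hbar x$, $x\in\mathfrak g$. It follows in general by the Leibniz rule.

### Proof of Theorem 4.1

Assume that $L_j=K^{\mathfrak g}$, and let $f_0\in K^{\mathfrak g}$. We must show that $f_0\in L_{j+1}$.

Choose $f_1,\dots,f_r\in K^{\mathfrak g}$ whose differentials form a basis of $\mathfrak z$. Lift $f_0,\dots,f_r$ to elements of $A$ that are invariant modulo $\hbar^j$. Clearing denominators multiplies each $f_i$ by a nonzero $p$-th power. So we may assume that each $f_i$ is the reduction of some $u_i\in U_\hbar$ with $[\mathfrak g,u_i]\subset\hbar^jU_\hbar$. By (c), the matrix of polynomials
$$\big(\gamma_{u_i}(df_l)\big)_{0\le i,l\le r}$$
is skew-symmetric with zero diagonal.

Let $\chi$ be a regular point of the given dense set at which $df_1,\dots,df_r$ are linearly independent. Such points are still dense. The vectors $a_i=df_i(\chi)$, $0\le i\le r$, lie in $\mathfrak g_\chi$ and span it. Let $\ell_i$ be the linear form $a\mapsto\gamma_{u_i}(a)(\chi)$ on $\mathfrak g_\chi$. By (b), it factors through $\mathfrak g_\chi/\mathfrak g_\chi^\circ$.

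If this quotient is zero, then $\ell_0=0$. Otherwise it is spanned by the class of some $a_l$. Since $\ell_l(a_l)=0$, we get $\ell_l=0$. Then $\ell_0(a_l)=-\ell_l(a_0)=0$, and again $\ell_0=0$.

Thus the polynomials $\gamma_{u_0}(df_l)$ vanish on a dense set, so $\gamma_{u_0}(\mathfrak z)=0$. By (a), $f_0\in L_{j+1}$. Induction on $j$ completes the proof. ∎

## 5. Proof of Theorem C

Let $\pi:\mathfrak g\to\mathfrak{gl}(V)$ be a restricted representation with central kernel, and let $\chi$ be regular. Then $\mathfrak a=\pi(\mathfrak n_\chi)$ is a space of commuting nilpotent operators. It is stable under the semilinear map $F(x)=x^p$.

We have $\mathfrak t_\chi\subset\mathfrak g_\chi^\circ$. If $a\in\mathfrak n_\chi$ and $\pi(a)^p=0$, then $a^{[p]}$ is central. So $(\operatorname{ad}a)^p=0$, and $a\in\mathfrak g_\chi^\circ$ by Proposition 2.3. Therefore
$$\dim\mathfrak g_\chi/\mathfrak g_\chi^\circ\ \le\ \dim\mathfrak a/(F\mathfrak a+\ker F)\ =\ \dim F\mathfrak a/F^2\mathfrak a .$$
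By Theorem 4.1, it suffices to show that the last dimension is at most 1.

**Case (1).** Take $\pi=\operatorname{ad}$. Since $C(\mathfrak g)\subset\mathfrak g_\chi$, we have $\dim\mathfrak a\le3$. The map $F$ induces a surjection $\mathfrak a/F\mathfrak a\to F\mathfrak a/F^2\mathfrak a$. Hence $2\dim F\mathfrak a/F^2\mathfrak a\le3$.

**Case (2).** Let $\dim V\le2p$. We show that $\dim F\mathfrak a\le1$. Let $\mathfrak m$ be the commutative nilpotent algebra generated by $\mathfrak a$. Put $V_0=V$ and $V_i=\mathfrak m^iV$. If $V_p=0$ then $F\mathfrak a=0$, so assume
$$V_0\supsetneq V_1\supsetneq\cdots\supsetneq V_p\ne0 .$$

Suppose that $\dim V_i/V_{i+1}\ge2$ for all $1\le i\le p-1$. Then $\dim V/V_1=\dim V_p=1$ and $V_{p+1}=0$. So $F\mathfrak a$ lies in the line $\operatorname{Hom}(V/V_1,V_p)$.

Otherwise $\dim V_i/V_{i+1}=1$ for some $1\le i\le p-1$. Choose $w=xv\in V_i\setminus V_{i+1}$ with $x\in\mathfrak m$ and $v\in V_{i-1}$. By Nakayama's lemma, $V_i=kw+\mathfrak mw$. Since $\mathfrak mw=x\mathfrak mv\subset xV_i$, it follows that $V_i=k[x]w$.

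Given $y\in\mathfrak a$, write $yw=g(x)w$ for a polynomial $g$ with $g(0)=0$. Then $y-g(x)$ lies in $\mathfrak m$ and kills $V_i$, so $(y-g(x))^{i+1}=0$. Hence $y^p=g(x)^p$. This lies in $kx^p$, because $x^{2p}=0$. ∎

## 6. Characteristics two and three

**Theorem 6.1.** *If $p\in\{2,3\}$, every nilpotent restricted derivation of a finite-dimensional restricted Lie algebra is pure.*

Theorem B follows at once. For regular $\chi$, the subspace $\mathfrak g_\chi^\circ$ contains $\mathfrak t_\chi$ by definition and contains $\mathfrak n_\chi$ by Theorem 6.1. So $\mathfrak g_\chi^\circ=\mathfrak g_\chi$, and Theorem 4.1 applies.

To prove Theorem 6.1 we use the semisimplification of the tensor category of $R$-modules, where $R=k[c]/(c^p)$. For an $R$-module $X$ write $X^c=\ker c$, and put
$$\Phi^{\mathrm{ev}}X=X^c/(X^c\cap cX),\qquad \Phi^{\mathrm{odd}}X=(X^c\cap cX)/c^{p-1}X .$$
We need the following standard fact; see [O], [K, §3] and [Sm, Lemma 1.4].

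**(F4)** *The functor $\Phi=\Phi^{\mathrm{ev}}\oplus\Phi^{\mathrm{odd}}$ is a $k$-linear symmetric monoidal functor to vector spaces if $p=2$, and to super vector spaces if $p=3$. On classes of $x\in X^c$ and $y\in Y^c$ in the even parts, the tensor structure is $\bar x\otimes\bar y\mapsto\overline{x\otimes y}$.*

Here $\Phi J_1=k$ and $\Phi J_p=0$. For $p=3$, $\Phi J_2$ is an odd line. Since $\Phi$ commutes with filtered colimits, (F4) also applies to infinite-dimensional modules.

*Proof of Theorem 6.1.* Let $\delta$ be a restricted derivation of $\mathfrak g$ with $\delta^{p^e}=0$. We use induction on $e$, for all $\mathfrak g$ simultaneously. Proposition 2.3 covers $e\le1$.

Let $e\ge2$ and put $c=\delta^{p^{e-1}}$. This is a restricted derivation with $c^p=0$, and it commutes with $\delta$. Set
$$\mathfrak h=\Phi^{\mathrm{ev}}\mathfrak g,\qquad \mathfrak o=\Phi^{\mathrm{odd}}\mathfrak g,\qquad H=\Phi U .$$

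**Step 1: $\delta$ is pure on $\mathfrak h$.** The Lie algebra $\mathfrak h$ is the quotient of $\mathfrak g^c$ by the $\delta$-stable ideal $\mathfrak g^c\cap c\mathfrak g$. Choose elements $b_i\in\mathfrak g^c$ whose classes form a basis of $\mathfrak h$. Then $b_i^{[p]}=b_i^p-\xi(b_i)$ is killed by $c$. By Jacobson's theorem [J1, Ch. V, §7], $\mathfrak h$ has a $p$-map that sends $\bar b_i$ to the class of $b_i^{[p]}$.

The $\delta$-equivariant map $U(\mathfrak g^c)\to U(\mathfrak h)$ sends the $\xi(b_i)$ to generators of the $p$-centre of $U(\mathfrak h)$. So $\delta$ induces a restricted derivation of $\mathfrak h$. It satisfies $\delta^{p^{e-1}}=0$, and hence it is pure by induction.

**Step 2: the structure of $H$.** By (F4), $H$ is a cocommutative Hopf superalgebra. The operator $\delta$ acts on it as an even derivation and coderivation.

By Proposition 2.3, the PBW filtration of $U$ splits over $R$. Hence the spaces $H_m=\Phi U_m$ form a Hopf filtration of $H$, with $H_0=k$ and $\operatorname{gr}H=\Phi S$.

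By (1) and Lemma 2.2,
$$\Phi S(J_1)=k[y],\qquad \Phi S(J_p)=k[y^p],$$
and, for $p=3$,
$$\Phi S(J_2)=k[y^3]\otimes(k\oplus\Phi J_2).$$
Decompose $\mathfrak g$ into Jordan blocks for $c$, and let $y_1,\dots,y_t$ be generators of the blocks of size greater than 1. Since $\Phi$ is monoidal,
$$\operatorname{gr}H=S(\mathfrak h)\otimes k[y_1^p,\dots,y_t^p]\otimes{\textstyle\bigwedge}\mathfrak o . \tag{3}$$
The elements of $\mathfrak h$ and $\mathfrak o$ and the elements $y_i^p$ are primitive.

Let $\zeta_i\in H$ be the class of $\xi(y_i)$. These elements are even, central, primitive and killed by $\delta$. Let $H'\subset H$ be the subalgebra generated by $\mathfrak h$ and the $\zeta_i$. By (3) and the PBW theorem,
$$H'=U(\mathfrak h)\otimes k[\zeta_1,\dots,\zeta_t],\qquad \operatorname{gr}H'=S(\mathfrak h)\otimes k[y_1^p,\dots,y_t^p].$$

We claim that
$$H'=\{h\in H:\Delta h\in H^{\mathrm{ev}}\otimes H^{\mathrm{ev}}\}. \tag{4}$$
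The inclusion $\subset$ is clear. Let $h$ belong to the right side. Its leading symbol $h_0$ satisfies the same condition in $\operatorname{gr}H$. For a basis $(o_i)$ of $\mathfrak o$, the component of $\Delta h_0$ in $\mathfrak o\otimes\operatorname{gr}H$ is $\sum_io_i\otimes\partial h_0/\partial o_i$. So all odd partial derivatives of $h_0$ vanish, and $h_0\in\operatorname{gr}H'$. Subtracting a lift of $h_0$ in $H'$ and using induction on the degree proves (4).

**Step 3: a retraction.** We construct a linear map $\rho:H\to H'$ that commutes with $\delta$ and fixes $\mathfrak h$ pointwise. If $p=2$, then $H=H'$ and we take the identity. If $p=3$, we imitate the polar decomposition in a group with an involution.

Let $E$ be $H$ or $H\otimes H$. The even linear maps $H\to E$ form an algebra under convolution $*$, with unit $\varepsilon$. If $g(1)=1$, then $(g-\varepsilon)^{*j}$ vanishes on $H_{j-1}$. So for $\lambda\in\mathbb Z[1/2]$ we may define
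$$g^\lambda=\sum_{j\ge0}\binom{\lambda}{j}(g-\varepsilon)^{*j},$$
since the coefficients lie in $\mathbb Z[1/2]$. The usual laws of exponents hold, being identities of formal power series. In particular $(g*g')^\lambda=g^\lambda*g'^\lambda$ when $g$ and $g'$ commute. All powers and inverses in this step refer to convolution.

Let $G$ be the set of even maps $g:H\to H$ with $g(1)=1$ and $\Delta g=(g\otimes g)\Delta$. If $i_1,i_2:H\to H\otimes H$ are the two inclusions, the last condition reads
$$\Delta g=(i_1g)*(i_2g).$$
Composition with the algebra maps $\Delta,i_1,i_2$ respects convolution and the powers just defined. By cocommutativity, $i_1g$ commutes with $i_2g'$ for all $g,g'$. It follows that $G$ is a group and is closed under $g\mapsto g^\lambda$.

Let $\iota$ be the identity map of $H$ and $\theta$ its parity automorphism. Both lie in $G$. Define
$$q=\theta^{-1}*\iota,\qquad \rho=\iota*q^{-1/2}\in G .$$
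The map $g\mapsto\theta\circ g$ respects convolution and powers, and it exchanges $\iota$ and $\theta$. Thus $\theta\circ q=q^{-1}$, and
$$\theta\circ\rho=\theta*q^{1/2}=\iota*q^{-1}*q^{1/2}=\rho .$$
So $\rho(H)\subset H^{\mathrm{ev}}$. Since $\rho\in G$, equation (4) gives $\rho(H)\subset H'$.

Because $\delta$ is both a derivation and a coderivation, the maps that commute with $\delta$ are closed under convolution and under the series above. They include $\iota$ and $\theta$, hence also $\rho$. Finally, if $x$ is even and primitive, then $q(x)=x-\theta(x)=0$, so $\rho(x)=x$.

Composing $\rho$ with the map $H'\to U(\mathfrak h)$ given by $\zeta_i\mapsto0$, we obtain a $\delta$-equivariant linear map
$$\rho':H\to U(\mathfrak h)$$
that fixes $\mathfrak h$ pointwise.

**Step 4: conclusion.** Suppose that $x=\delta u$ with $x\in\mathfrak g$ and $u\in U$. Then $cu=\delta^{p^{e-1}-1}x\in\mathfrak g$. Since $c$ is pure, $cu=cu_0$ for some $u_0\in\mathfrak g$. Replacing $(u,x)$ by $(u-u_0,\,x-\delta u_0)$, we may assume that $cu=0$. Then also $cx=0$.

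The classes of $u$ and $x$ in $H^{\mathrm{ev}}$ satisfy $\bar x=\delta\bar u$. Applying $\rho'$ gives
$$\bar x=\delta\rho'(\bar u)\in\mathfrak h\cap\delta U(\mathfrak h).$$
By Step 1, $\bar x\in\delta\mathfrak h$. Therefore $x\in\delta\mathfrak g+c\mathfrak g=\delta\mathfrak g$, and $\delta$ is pure. ∎

**Remark.** The hypothesis $p\le3$ is used only in this section. For $p\ge5$ the semisimplification is the Verlinde category $\mathrm{Ver}_p$. It has simple objects other than the even and odd lines, and the parity retraction does not remove all of them. By §5, any counterexample to KW1 in these characteristics must have the following property: for generic $\chi$, the $p$-th power map on $\operatorname{ad}\mathfrak n_\chi$ has at least two Jordan blocks of size at least two.
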